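\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathrsfs}
\usepackage[svgnames]{xcolor}
\usepackage[colorlinks=true,citecolor=Indigo,linkcolor=Indigo]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand*{\ZZ}{\mathbf{Z}}
\newcommand*{\QQ}{\mathbf{Q}}
\newcommand*{\RR}{\mathbf{R}}
\newcommand*{\CC}{\mathbf{C}}
\newcommand*{\FF}{\mathbf{F}}
\newcommand*{\sP}{\mathscr{P}}
\newcommand*{\sL}{\mathscr{L}}
\newcommand*{\fp}{\mathfrak{p}}
\newcommand*{\se}{\subseteq}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\EE}{\mathrm{E}}
\newcommand*{\GL}{\mathrm{GL}}
\newcommand*{\wh}{\widehat}
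\newcommand*{\wt}{\widetilde}
\newcommand*{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Span}{Span}

\title[Eigenfunctionals for non-commuting operators]{Eigenfunctionals for non-commuting positive operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the monoids for which Monod's joint eigenfunctional theorem holds and prove that, contrary to his conjecture, they are closed under direct products. For finitely generated groups we show that the optimal bound on the eigenvalues is a growth rate, and we determine which complex linear groups and which metabelian groups always have eigenfunctionals.
\end{abstract}
\maketitle
\thispagestyle{empty}

\section{Introduction}
Monod~\cite{Monod_eigen} proved an algebraic analogue of the Krein--Rutman theorem~\cite{KR} for commutative monoids of positive operators. The following result says exactly how much commutativity it requires.

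\begin{ithm}\label{thm:char}
For any monoid $S$, the following are equivalent.
\begin{enumerate}[label=\upshape(\roman*)]
\item Whenever $S$ acts by positive linear maps on a non-singular ordered vector space $V$ and $v\gneqq 0$ has order-bounded orbit, the orbit ideal $V_{Sv}$ carries a positive linear functional $J$ with
\begin{equation}\label{eq:eigen}
J(v)=1 \quad\text{and}\quad J(su)=\chi(s)\,J(u) \quad (\forall\, s\in S\ \forall\, u\in V_{Sv})
\end{equation}
for some monoid homomorphism $\chi\colon S\to[0,1]$.
\item For every finite set $A\se S$ and every $\eps>0$ there is a summable function $\rho\geq 0$ on $S$ with $\rho(1)>0$ and
\begin{equation*}
\rho a\leq (1+\eps)\rho, \qquad |\rho ab-\rho ba|\leq \eps\rho \qquad (\forall\, a,b\in A).
\end{equation*}
\end{enumerate}
\end{ithm}

The inequalities in~(ii) are pointwise, and $\rho s$ is the convolution $(\rho s)(y)=\sum_{xs=y}\rho(x)$. The terminology in~(i) is that of~\cite{Monod_eigen}. Thus $V$ is \textbf{non-singular} if no $v\gneqq 0$ is annihilated by all positive linear functionals, an orbit is \textbf{order-bounded} if it lies below a single vector, and the \textbf{orbit ideal} is
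\begin{equation*}
V_{Sv}=\big\{u\in V : \pm u\leq wv \text{ for some } w\in\RR_+[S]\big\}.
\end{equation*}
Here $\RR_+=[0,\infty)$, and $\RR_+[S]$ is the positive cone of the monoid algebra $\RR[S]$.

We call~(i) the \textbf{eigenfunctional property}. If $S$ is commutative, then
\begin{equation*}
\rho=\prod_{a\in A}\ \sum_{n\geq 0}(1+\eps)^{-n}a^n
\end{equation*}
satisfies~(ii), and we recover Monod's theorem. If $\chi$ is allowed to take any values in $\RR_+$, we speak of the \textbf{weak eigenfunctional property}.

\medskip
Monod asks in~\cite{Monod_eigen} whether the existence of eigenfunctionals passes from two groups or monoids to their product, and he conjectures a negative answer. The difficulty is that one cannot treat the factors in turn as for the Markov--Kakutani theorem. An eigenfunctional for the first factor is only defined on a smaller ideal, and even if it extends, it may be unbounded along the second factor. Nevertheless, the conjecture is false, whether or not the eigenvalues are required to lie in $[0,1]$.

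\begin{ithm}\label{thm:prod}
If two monoids $S_1$ and $S_2$ have the eigenfunctional property, then so does $S_1\times S_2$.

The same holds for the weak eigenfunctional property if at least one of them is countable.
\end{ithm}

Each of the two properties passes to quotients, so this applies to the monoid generated by two commuting submonoids as well.

\medskip
For groups, the size of the eigenvalues can be read off from growth. Write $\omega(X)=\lim_n|X^n|^{1/n}$ for a non-empty finite subset $X$ of a monoid. If the group $G$ is generated by a finite symmetric set $A\ni 1$, we define
\begin{equation*}
\gamma(G,A)=\sup\big\{\omega(A\cup F) : F\se[G,G]\text{ finite}\big\}\ \in[1,\infty].
\end{equation*}
This is the growth rate that can be reached by adding elements of the commutator subgroup to the generators. Its finiteness does not depend on $A$.

\begin{ithm}\label{thm:growth}
Let $G$ and $A$ be as above and let $1\leq r<\infty$. The following are equivalent.
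\begin{enumerate}[label=\upshape(\roman*)]
\item For all $V$ and $v$ as in Theorem~\ref{thm:char}, there is a positive functional $J$ satisfying~\eqref{eq:eigen} with $\chi(a)\leq r$ for all $a\in A$.
\item $\gamma(G,A)\leq r$.
\end{enumerate}
In particular, $G$ has the weak eigenfunctional property if $\gamma(G,A)$ is finite.
\end{ithm}

\begin{rem}\label{rem:growth}
(i)~Exponential growth is compatible with $\gamma<\infty$. Take $G=(\ZZ/k)\wr\ZZ$, and let $A$ consist of the shifts $t^{\pm1}$ and the lamp group at the origin. For fixed $F$, an element of $(A\cup F)^n$ has its lamps in an interval of length $n+O(1)$ containing the origin, so $\gamma\leq k$. If $F$ consists of the configurations on $L$ consecutive sites with sum zero, then $|(Ft^L)^m|=k^{(L-1)m}$. Hence $\gamma=k$. This eigenvalue occurs for the Haar measure of $(\ZZ/k)(\!(t)\!)$.

(ii)~For groups, the eigenfunctional property is the fixed-point property for cones of~\cite{Monod_cones}; see Remark~\ref{rem:linfty}. Groups of subexponential growth were known to have it, by~\cite{Jenkins} and~\cite[Thm.~8]{Monod_cones}. The converse was known for solvable groups by work of Rosenblatt~\cite{Rosenblatt}, and the endpoint $r=1$ of Theorem~\ref{thm:growth} gives it for all finitely generated groups. Together with Theorem~\ref{thm:prod}, this shows that the examples requested in Problems~43 and~44 of~\cite{Monod_cones} do not exist.
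\end{rem}

It is pointed out in~\cite{Monod_eigen} that eigenfunctionals can fail to exist for metabelian groups. We can say precisely when this happens, and likewise for complex linear groups.

\begin{ithm}\label{thm:class}
Let $G$ be a finitely generated group.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $G$ is metabelian, it has the weak eigenfunctional property if and only if $[G,G]$ has Krull dimension at most one as a module over $\ZZ\big[G/[G,G]\big]$.
\item If $G<\GL_d(\CC)$, it has the weak eigenfunctional property if and only if $[G,G]$ is virtually nilpotent of finite Hirsch length.
\end{enumerate}
In both cases, these conditions are equivalent to $\gamma(G,A)<\infty$.
\end{ithm}

Here is a concrete consequence. Let a group with the weak eigenfunctional property act cocompactly on a locally compact Hausdorff space $X\neq\varnothing$. Take $V=C_b(X)$ and let $v\geq 0$ be a compactly supported function that does not vanish identically on any orbit. Its orbit ideal is $C_c(X)$. Therefore \emph{$X$ carries a non-zero Radon measure that each group element multiplies by a constant}. By Theorem~\ref{thm:class}, this applies to the groups $\mathrm{BS}(1,n)$, $(\ZZ/k)\wr\ZZ$ and $\ZZ^d\rtimes\ZZ$, and to a finite index subgroup of any polycyclic group.

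Such measures were constructed by Plante~\cite{Plante} for polycyclic groups acting on the line. Invariant rays in cones with a \emph{compact} base go back to Furstenberg~\cite{Furstenberg} and Conze--Guivarc'h~\cite{CG}; the cones of functionals considered here generally have no such base. The dimension threshold in Theorem~\ref{thm:class}(i) also appears in Jacoboni's work on return probabilities~\cite{Jacoboni}.

\medskip
All four theorems rest on a more technical criterion, in which the admissible eigenvalues can be prescribed at will. Let $\wh S$ be the space of \textbf{characters}, that is, of homomorphisms from $S$ to the multiplicative monoid $\RR_+$, with the topology of pointwise convergence. We extend characters linearly to $\RR[S]$. For $\Omega\se\wh S$, we say that $S$ has \textbf{property $\EE(\Omega)$} if Theorem~\ref{thm:char}(i) holds with the requirement $\chi\in\Omega$ in place of $\chi\leq 1$.

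We work in the real convolution algebra $\ell^1(S)$, whose unit $1$ is the point mass at the identity. A \textbf{test} $P$ is a finite list of pairs $(z_i,w_i)\in\RR[S]\times\RR_+[S]$. It can be evaluated on $\rho\in\ell^1(S)^+$ and on $\chi\in\wh S$:
\begin{equation*}
P(\rho)=\sum_i(\rho z_i)^+w_i,\qquad \wh P(\chi)=\sum_i\chi(z_i)^+\chi(w_i),
\end{equation*}
where $x^+$ is the positive part of $x$. We call $P$ a \textbf{defect at $\chi$} if $\chi(z_i)=0$ for all~$i$. A family $\sP$ of tests \textbf{has a solution} if there are $P_1,\ldots,P_n\in\sP$ and $\rho_1,\ldots,\rho_n\in\ell^1(S)^+$ with
\begin{equation*}
1+P_1(\rho_1)+\cdots+P_n(\rho_n)\ \leq\ \rho_1+\cdots+\rho_n .
\end{equation*}

\begin{ithm}\label{thm:tests}
For any monoid $S$ and any $\Omega\se\wh S$, the following are equivalent.
\begin{enumerate}[label=\upshape(\roman*)]
\item $S$ has property $\EE(\Omega)$.
\item A family $\sP$ of tests has a solution whenever each $\chi\in\Omega$ satisfies $\wh P(\chi)<1$ for some $P\in\sP$.
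\item Every family $(P_\chi)_{\chi\in\Omega}$, where $P_\chi$ is a defect at $\chi$, has a solution.
\item Let $S$ act by positive linear maps on any ordered vector space $V$ and let $v\geq 0$. If some positive linear functional $\zeta$ on $\Span(Sv)$ satisfies $\zeta(v)>0$ and $\sup_s\zeta(sv)<\infty$, then~\eqref{eq:eigen} holds for some positive functional $J$ on $V_{Sv}$ and some $\chi\in\Omega$.
\end{enumerate}
\end{ithm}

The hypothesis in~(iv) is the one used in the most general theorem of~\cite{Monod_eigen}. Thus all our results hold under that hypothesis too.

\medskip
We end this introduction with two examples. The eigenfunctional property implies subexponential growth (Lemma~\ref{lem:growth}), but for monoids the converse is far from true. In particular, Theorem~\ref{thm:prod} does not reduce to a statement about growth.

\begin{exam}
Let $S$ be the submonoid generated by $a,b$ in the Klein bottle group $\langle a,b\mid a^2=b^2\rangle$. It is cancellative of polynomial growth, and the ambient group has the eigenfunctional property. Let $S$ act on $\RR^2$ by
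\begin{equation*}
a(x,y)=(y/2,\,x/2),\qquad b(x,y)=(y,\,x/4).
\end{equation*}
The orbit of $v=(1,1)$ is bounded by $v$. A positive eigenfunctional $\alpha x+\beta y$ of $a$ has $\beta=\alpha$, whereas one of $b$ has $\beta=2\alpha$. So $S$ fails even the weak eigenfunctional property.
\end{exam}

\begin{exam}
Let $\sL$ be a set of words over a finite alphabet $A$ which contains the letters and is closed under taking factors. Then $S=\sL\cup\{0\}$ is a monoid, where concatenations outside $\sL$ are declared to be $0$. Let $c(w)$ count the places where two consecutive letters of $w$ differ. We claim that \emph{$S$ has the eigenfunctional property if and only if $c(w)=o(|w|)$ on $\sL$.}

Let $\rho$ satisfy Theorem~\ref{thm:char}(ii) for $A$ and $\eps<1$. Within $\sL$ we have $\rho(wa)\geq\rho(w)/2$. For letters $a\neq b$ we also have $\rho(wab)\geq\rho(w)/\eps$, because $\rho ba$ vanishes at $wab$. Thus $\|\rho\|_1\geq\rho(1)\,\eps^{-c(w)/2}\,2^{-|w|}$ for all $w\in\sL$. As $\eps$ is arbitrary, $c(w)=o(|w|)$.

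Conversely, assume this estimate. At most $\binom nj|A|^{j+1}$ words of length $n$ have $c(w)=j$, so $\rho(w)=M^{c(w)}(1+\eta)^{-|w|}$ is summable on $\sL$ for all $M\geq1$ and $\eta>0$. For $s\in\sL$ we have $\rho s\leq M^{-c(s)}(1+\eta)^{|s|}\rho$ on $\sL$. If $s,t$ do not commute, then each of $st$ and $ts$ is either $0$ or has $c\geq1$. Hence, for any given finite subset of $S$ and any $\eps$, the required inequalities hold on $\sL$ when $\eta$ is small and $M$ is large. They hold at $0$ once $\rho(0)$ is chosen large enough, since $\rho(0)\leq(\rho s)(0)\leq\|\rho\|_1$ for all $s\in S$.
\end{exam}

\section{Proof of the theorems}
The monoid $S$ acts on $\ell^\infty(S)$ by $(sf)(x)=f(xs)$. This action is dual to right convolution:
\begin{equation*}
\pair{\rho z}{f}=\pair{\rho}{zf}\qquad(\rho\in\ell^1(S),\ z\in\RR[S],\ f\in\ell^\infty(S)).
\end{equation*}
The space $\ell^\infty(S)$ is non-singular and each of its orbits is bounded by a constant function. A positive functional satisfying~\eqref{eq:eigen} will be called a \textbf{$\chi$-eigenfunctional} for $v$.

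We usually specify a test by the formula for $P(\rho)$. For instance, $\rho w$ and $|\rho z|w=(\rho z)^+w+(-\rho z)^+w$ are tests. Tests can be added and multiplied by positive constants, and so can defects at a given character. The function $\wh P$ is continuous on $\wh S$. For $\rho,\rho',\tau\in\ell^1(S)^+$ we have
\begin{equation}\label{eq:sub}
P(\rho+\rho')\leq P(\rho)+P(\rho'),\qquad P(\tau\rho)\leq\tau P(\rho),
\end{equation}
the latter because $(\tau x)^+\leq\tau x^+$ for all $x\in\ell^1(S)$. By the first inequality, a solution never needs to use the same test twice.

To a family $\sP$ of tests we associate the convex cone
\begin{equation*}
K(\sP)=\Big\{x\in\ell^1(S) : x\leq\sum_{j=1}^n\big(\rho_j-P_j(\rho_j)\big)\text{ for some }n\geq0,\ P_j\in\sP,\ \rho_j\in\ell^1(S)^+\Big\}.
\end{equation*}
Thus $\sP$ has a solution if and only if $1\in K(\sP)$. By~\eqref{eq:sub}, this cone is stable under left multiplication by $\ell^1(S)^+$. We can therefore treat it like a left ideal in a Banach algebra, which cannot come close to the unit without containing it. This is what turns estimates in norm into pointwise inequalities.

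\begin{lem}\label{lem:dual}
Suppose that $\sP$ has no solution. Then there is $f\in\ell^\infty(S)^+$ with $f(1)>0$ such that every test $(z_i,w_i)_i$ in $\sP$ admits functions $u_i$ with
\begin{equation*}
0\leq u_i\leq w_if\qquad\text{and}\qquad f\leq\sum_iz_iu_i .
\end{equation*}
\end{lem}

\begin{proof}
Write $K=K(\sP)$. Suppose that some $x\in K$ satisfies $\|1-x\|_1<1$, and put $e=(1-x)^+$. Then $1-e\leq x$, so $1-e\in K$. The series $\tau=\sum_{n\geq0}e^n$ converges in $\ell^1(S)^+$, and $1=\tau(1-e)\in K$, which we have excluded.

Thus $K$ misses the open unit ball around $1$. The Hahn--Banach theorem provides $f\in\ell^\infty(S)$ with $f(1)>0$ and $\pair xf\leq0$ for all $x\in K$. Since $K$ contains $-\ell^1(S)^+$, we have $f\geq0$. Moreover,
\begin{equation}\label{eq:dual}
\pair\rho f\leq\pair{P(\rho)}f\qquad(\forall\,P\in\sP\ \forall\,\rho\in\ell^1(S)^+).
\end{equation}

Fix $P=(z_i,w_i)_i$ in $\sP$ and let $U$ be the set of all sums $\sum_iz_iu_i$ with $0\leq u_i\leq w_if$. It is convex and weak-* compact, since order intervals are weak-* compact and each $z_i$ acts as an adjoint operator. We must show that $U$ meets the weak-* closed convex set $f+\ell^\infty(S)^+$. If not, some $\rho\in\ell^1(S)$ satisfies
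\begin{equation*}
\sup_{u\in U}\pair\rho u<\inf_{h\geq0}\pair\rho{f+h}.
\end{equation*}
The infimum being finite, $\rho\geq0$ and the right hand side is $\pair\rho f$. The left hand side is $\sum_i\pair{(\rho z_i)^+}{w_if}=\pair{P(\rho)}f$. This contradicts~\eqref{eq:dual}.
\end{proof}

In the other direction, the absence of a $\chi$-eigenfunctional is always witnessed by a single inequality.

\begin{lem}\label{lem:witness}
Let $S$ act by positive linear maps on $V$, let $v\geq0$ and $\chi\in\wh S$. If there is no $\chi$-eigenfunctional for $v$, then $v\leq\sum_iz_iu_i$ for finitely many $u_i\in V_{Sv}$ and $z_i\in\RR[S]$ with $\chi(z_i)=0$.
\end{lem}

\begin{proof}
Let $N\se V_{Sv}$ be the subspace of all such sums, and assume that no element of $N$ dominates $v$. For $u\in V_{Sv}$, set
\begin{equation*}
p(u)=\inf\big\{c\in\RR : u\leq cv+n\text{ for some }n\in N\big\}.
\end{equation*}
There are such numbers $c$, because $u\leq wv=\chi(w)v+(w-\chi(w))v$ for some $w$. If $u\leq cv+n$ and $-u\leq c'v+n'$, then $c+c'\geq0$ by our assumption. Hence $p$ is real-valued, and it is sublinear. Choose a linear functional $J\leq p$. We have $p\leq0$ on $N$ and on negative vectors, and $p(\pm v)\leq\pm1$. Therefore $J$ vanishes on $N$, is positive, and satisfies $J(v)=1$. It is thus a $\chi$-eigenfunctional.
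\end{proof}

As in~\cite[\S3]{Monod_cones}, we pass from $V$ to $\ell^\infty(S)$ through matrix coefficients. Let $v$ and $\zeta$ be as in Theorem~\ref{thm:tests}(iv). Since $\Span(Sv)$ majorizes $V_{Sv}$, Kantorovich's theorem~\cite[Thm.~1.36]{AT} extends $\zeta$ positively to $V_{Sv}$. Define
\begin{equation}\label{eq:coeff}
\wt u(x)=\zeta(xu)\qquad(u\in V_{Sv},\ x\in S).
\end{equation}
If $\pm u\leq wv$, then $|\wt u|\leq w\wt v$, and $\wt v$ is bounded by assumption. So $u\mapsto\wt u$ is a positive equivariant linear map $V_{Sv}\to\ell^\infty(S)$, and $\wt v(1)>0$.

\begin{proof}[Proof of Theorem~\ref{thm:tests}]
(i)$\Rightarrow$(ii). Suppose that a family $\sP$ as in~(ii) has no solution, and take $f$ from Lemma~\ref{lem:dual}. By~(i), there is a $\chi$-eigenfunctional $J$ for $f$ with $\chi\in\Omega$. Choose $P=(z_i,w_i)_i$ in $\sP$ with $\wh P(\chi)<1$. The corresponding functions $u_i$ lie in the orbit ideal of $f$ and satisfy $0\leq J(u_i)\leq\chi(w_i)$. We reach the contradiction
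\begin{equation*}
1=J(f)\leq\sum_i\chi(z_i)J(u_i)\leq\wh P(\chi)<1 .
\end{equation*}

(ii)$\Rightarrow$(iii). A defect $P$ at $\chi$ has $\wh P(\chi)=0$.

(iii)$\Rightarrow$(iv). Suppose that no $\chi\in\Omega$ has an eigenfunctional for $v$. For each $\chi\in\Omega$, take $z_i,u_i$ from Lemma~\ref{lem:witness} and choose $w_i\in\RR_+[S]$ with $\pm u_i\leq w_iv$. Then $P_\chi(\rho)=\sum_i|\rho z_i|w_i$ is a defect at $\chi$, and for $\rho\geq0$ we have
\begin{equation*}
\pair\rho{\wt v}\leq\sum_i\pair{\rho z_i}{\wt u_i}\leq\sum_i\pair{|\rho z_i|}{w_i\wt v}=\pair{P_\chi(\rho)}{\wt v}.
\end{equation*}
Pairing a solution of $(P_\chi)_{\chi\in\Omega}$ with $\wt v$ now gives $\wt v(1)\leq0$, which is false.

(iv)$\Rightarrow$(i). Non-singularity gives a positive functional $\zeta$ on $V$ with $\zeta(v)>0$, and a positive functional is bounded on any order-bounded orbit in $V^+$.
\end{proof}

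\begin{rem}\label{rem:linfty}
The implication (i)$\Rightarrow$(ii) used only the action on $\ell^\infty(S)$, so it suffices to check $\EE(\Omega)$ there. On a group, the only character bounded by one is trivial. Hence a group has the eigenfunctional property exactly when every bounded $f\gneqq0$ admits an invariant integral normalised for $f$. By~\cite[Thm.~7]{Monod_cones}, this is the fixed-point property for cones. That theorem also gives a Reiter condition for each $f$; the point of Theorem~\ref{thm:char} is that one function $\rho$ serves for all $f$.
\end{rem}

We turn to products. We shall use the following elementary estimate.

\begin{lem}\label{lem:symbol}
For every test $P$ and every $\chi\in\wh S$ there is a defect $D$ at $\chi$ such that $P(\rho)\leq\wh P(\chi)\rho+D(\rho)$ for all $\rho\in\ell^1(S)^+$.
\end{lem}

\begin{proof}
It suffices to treat one pair $(z,w)$, for which we combine
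\begin{align*}
(\rho z)^+w&\leq\chi(z)^+\rho w+\big(\rho(z-\chi(z))\big)^+w,\\
\rho w&\leq\chi(w)\rho+\big(\rho(w-\chi(w))\big)^+ .\qedhere
\end{align*}
\end{proof}

The characters of $S_1\times S_2$ are the products of a character of $S_1$ and a character of $S_2$; we identify them with pairs $(\chi,\psi)$. The space of characters bounded by one is compact, and the space of all characters of a countable monoid is second countable. Both parts of Theorem~\ref{thm:prod} are therefore special cases of the next statement.

\begin{thm}\label{thm:prod-bis}
Suppose that $S_1$ has $\EE(\Omega_1)$, that $S_2$ has $\EE(\Omega_2)$, and that $\Omega_2$ is a Lindel\"of space. Then $S_1\times S_2$ has $\EE(\Omega_1\times\Omega_2)$.
\end{thm}

We shall solve one problem on $S_1$ for each character of $S_2$, and only afterwards decide which problem to solve on $S_2$. A similar order of choices occurs in the product theorem for asymptotic property~C, see~\cite{BN,Davila}. Here an additional step is needed, because the various solutions on $S_1$ are not pointwise comparable.

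\begin{proof}[Proof of Theorem~\ref{thm:prod-bis}]
We verify Theorem~\ref{thm:tests}(iii). Let a defect $D_{\chi,\psi}$ be given at each $(\chi,\psi)\in\Omega_1\times\Omega_2$, and let $K\se\ell^1(S_1\times S_2)$ be the cone of this family. Our goal is $1\otimes1\in K$. Throughout, $\rho$ ranges over $\ell^1(S_1)^+$ and $\sigma$ over $\ell^1(S_2)^+$.

\medskip
\emph{Step 1: separating the variables.} We claim that for each $(\chi,\psi)$ there are a defect $Q$ at $\chi$, a defect $R$ at $\psi$, and elements $r\in\RR_+[S_1]$, $q\in\RR_+[S_2]$ such that
\begin{equation}\label{eq:split}
D_{\chi,\psi}(\rho\otimes\sigma)\leq Q(\rho)\otimes\sigma q+\rho r\otimes R(\sigma)\qquad(\forall\,\rho,\sigma).
\end{equation}
Indeed, the identity
\begin{equation*}
s\otimes t-\chi(s)\psi(t)=(s-\chi(s))\otimes t+\chi(s)\,1\otimes(t-\psi(t))
\end{equation*}
shows that the kernel of $(\chi,\psi)$ in $\RR[S_1\times S_2]$ is spanned by tensors $y\otimes y'$ with $\chi(y)=0$ or $\psi(y')=0$. Every element of $\RR_+[S_1\times S_2]$ is a sum of tensors $w\otimes w'$ with $w,w'\geq0$. Thus the left hand side of~\eqref{eq:split} is at most a fixed finite sum of terms $|\rho y|w\otimes|\sigma y'|w'$ with $y,y',w,w'$ of this kind. If $\chi(y)=0$, the first factor is a defect at $\chi$ and the second is at most $\sigma|y'|w'$. Otherwise, the second factor is a defect at $\psi$ and the first is at most $\rho|y|w$. Summing the factors of each of these four types defines $Q$, $q$, $R$ and $r$.

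\medskip
\emph{Step 2: the first factor.} We claim that each $\psi\in\Omega_2$ has an open neighbourhood $U_\psi\se\wh S_2$ and an element $\theta_\psi\in\ell^1(S_1)^+$ with the following property: for every $\varphi\in U_\psi$ there is a defect $D$ at $\varphi$ such that
\begin{equation}\label{eq:half}
1\otimes\sigma-\theta_\psi\otimes D(\sigma)\in K\qquad(\forall\,\sigma).
\end{equation}
Fix $\psi$ and write $Q_\chi,R_\chi,r_\chi,q_\chi$ for the data of Step~1. Choose numbers $M_\chi>\psi(q_\chi)$ and $\delta_\chi>0$ with $\delta_\chi\,\chi(r_\chi)<1$. The test $M_\chi Q_\chi(\rho)+\delta_\chi\rho r_\chi$ takes a value less than one at $\chi$. Theorem~\ref{thm:tests}(ii) for $S_1$ thus gives a finite set $X\se\Omega_1$ and elements $\rho_\chi\in\ell^1(S_1)^+$ with
\begin{equation}\label{eq:first}
1+\sum_{\chi\in X}\big(M_\chi Q_\chi(\rho_\chi)+\delta_\chi\rho_\chi r_\chi\big)\leq\sum_{\chi\in X}\rho_\chi .
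\end{equation}
Define
\begin{align*}
\theta_\psi&=\sum_{\chi\in X}\big(Q_\chi(\rho_\chi)+\rho_\chi r_\chi\big),\\
U_\psi&=\big\{\varphi\in\wh S_2 : \varphi(q_\chi)<M_\chi\text{ and }\wh R_\chi(\varphi)<\delta_\chi\text{ for all }\chi\in X\big\}.
\end{align*}
The set $U_\psi$ is open and contains $\psi$. Given $\varphi\in U_\psi$, apply Lemma~\ref{lem:symbol} at $\varphi$ to the tests $\sigma q_\chi$ and $R_\chi(\sigma)$ for $\chi\in X$, and let $D$ be the sum of the resulting defects. Then
\begin{equation*}
\sigma q_\chi\leq M_\chi\sigma+D(\sigma),\qquad R_\chi(\sigma)\leq\delta_\chi\sigma+D(\sigma)\qquad(\forall\,\chi\in X\ \forall\,\sigma).
\end{equation*}
We insert these bounds into~\eqref{eq:split} and use~\eqref{eq:first}:
\begin{align*}
\sum_{\chi\in X}D_{\chi,\psi}(\rho_\chi\otimes\sigma)
&\leq\sum_{\chi\in X}\big(M_\chi Q_\chi(\rho_\chi)+\delta_\chi\rho_\chi r_\chi\big)\otimes\sigma+\theta_\psi\otimes D(\sigma)\\
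&\leq\sum_{\chi\in X}\rho_\chi\otimes\sigma-1\otimes\sigma+\theta_\psi\otimes D(\sigma).
\end{align*}
By the definition of $K$, this proves~\eqref{eq:half}.

\medskip
\emph{Step 3: a common weight.} Since $\Omega_2$ is Lindel\"of, it is covered by countably many sets $U_{\psi_k}$. Choose $c_k>0$ with $\sum_kc_k\|\theta_{\psi_k}\|_1<1$, and define elements of $\ell^1(S_1)^+$ by
\begin{equation*}
\theta=\sum_kc_k\theta_{\psi_k},\qquad\tau=\sum_{n\geq0}\theta^n .
\end{equation*}
From $\tau=1+\tau\theta$ we get $\tau\geq1$ and $\tau\theta_{\psi_k}\leq c_k^{-1}\tau$ for all $k$.

For each $\varphi\in\Omega_2$, pick $k$ with $\varphi\in U_{\psi_k}$, take $D$ as in~\eqref{eq:half} and set $D_\varphi=c_k^{-1}D$. This is a defect at $\varphi$. Multiplying~\eqref{eq:half} on the left by $\tau\otimes1$, we see that $K$ contains $\tau\otimes\sigma-\tau\theta_{\psi_k}\otimes D(\sigma)$. It therefore contains the smaller element
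\begin{equation*}
\tau\otimes\big(\sigma-D_\varphi(\sigma)\big),
\end{equation*}
for all $\varphi\in\Omega_2$ and all $\sigma$. Finally, Theorem~\ref{thm:tests}(iii) for $S_2$ gives finitely many $\varphi_j$ and $\sigma_j$ with $\sum_j(\sigma_j-D_{\varphi_j}(\sigma_j))\geq1$. Hence $\tau\otimes1\in K$, and $1\otimes1\in K$ because $\tau\geq1$.
\end{proof}

Next, we remove the characters from the criterion when $\Omega$ is defined by upper bounds. Theorem~\ref{thm:char} is the case $\lambda=1$ of the following.

\begin{prop}\label{prop:char}
Let $\lambda\colon S\to\RR_+$ be any function and let $\Omega=\{\chi\in\wh S:\chi\leq\lambda\}$. Then $S$ has $\EE(\Omega)$ if and only if for all finite $A\se S$ and all $\eps>0$ there is $\rho\in\ell^1(S)^+$ with $\rho(1)>0$ and
\begin{equation}\label{eq:weight}
\rho a\leq(\lambda(a)+\eps)\rho,\qquad|\rho ab-\rho ba|\leq\eps\rho\qquad(\forall\,a,b\in A).
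\end{equation}
\end{prop}

\begin{proof}
Assume $\EE(\Omega)$. The test
\begin{equation*}
P(\rho)=\frac1\eps\sum_{a\in A}\big(\rho(a-\lambda(a))\big)^++\frac1\eps\sum_{a,b\in A}|\rho(ab-ba)|
\end{equation*}
has $\wh P=0$ on $\Omega$. By Theorem~\ref{thm:tests}(ii) and~\eqref{eq:sub}, there is $\rho\in\ell^1(S)^+$ with $1+P(\rho)\leq\rho$. This gives $\rho(1)\geq1$ and~\eqref{eq:weight}.

Conversely, let $v$ and $\zeta$ be as in Theorem~\ref{thm:tests}(iv), and use the notation~\eqref{eq:coeff}. For each pair $(A,\eps)$, choose $\rho$ as in the statement and set
\begin{equation*}
J_{A,\eps}(u)=\pair\rho{\wt u}\big/\pair\rho{\wt v}\qquad(u\in V_{Sv}).
\end{equation*}
The denominator is at least $\rho(1)\zeta(v)>0$. For $u\geq0$ and $a,b\in A$, \eqref{eq:weight} gives
\begin{equation*}
J_{A,\eps}(au)\leq(\lambda(a)+\eps)J_{A,\eps}(u),\qquad|J_{A,\eps}(abu-bau)|\leq\eps J_{A,\eps}(u).
\end{equation*}
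In particular, if $\pm u\leq wv$, then $|J_{A,\eps}(u)|\leq\sum_sw(s)(\lambda(s)+1)$ as soon as $A$ contains the support of $w$ and $\eps\leq1$. We can thus take a pointwise limit along an ultrafilter for which $A$ exhausts $S$ and $\eps\to0$. The limit takes the value $1$ at $v$. As $V_{Sv}$ is spanned by its positive elements, it belongs to the cone $C$ of positive functionals $J$ on $V_{Sv}$ such that, for all $a,b\in S$,
\begin{equation*}
J(abu)=J(bau)\quad(\forall\,u),\qquad J(au)\leq\lambda(a)J(u)\quad(\forall\,u\geq0).
\end{equation*}

This cone is convex and weak-* closed. Its elements satisfy $|J(u)|\leq J(v)\sum_sw(s)\lambda(s)$ when $\pm u\leq wv$. Therefore $B=\{J\in C:J(v)=1\}$ is a non-empty compact base of $C$. For $J\in C$ and $s\in S$, the functional $s^*J\colon u\mapsto J(su)$ is again in $C$, since
\begin{equation*}
J(sabu)=J(absu)=J(basu)=J(sbau)
\end{equation*}
and $J(sau)=J(asu)\leq\lambda(a)J(su)$ for $u\geq0$. By the definition of $C$, the maps $s^*$ commute on $C$.

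We are now in the classical situation of commuting maps on a cone with compact base (compare~\cite{KR}), and we recall the argument. By compactness and Zorn's lemma, there is a minimal non-zero closed convex subcone $C_1\se C$ invariant under all $s^*$. Given $s$, the continuous self-map
\begin{equation*}
J\longmapsto\frac{J+s^*J}{1+J(sv)}
\end{equation*}
of $B\cap C_1$ has a fixed point by the Schauder--Tychonoff theorem. Thus for some number $\chi(s)\geq0$, the closed convex cone $\{J\in C_1:s^*J=\chi(s)J\}$ is non-zero. It is invariant by commutativity, and hence equals $C_1$. So any $J\in B\cap C_1$ satisfies~\eqref{eq:eigen}. Then $\chi(s)=J(sv)$ is a character, and $\chi\leq\lambda$ because $J\in C$.
\end{proof}

The link with growth is the following consequence of summability.

\begin{lem}\label{lem:growth}
Suppose that $S$ has $\EE(\Omega)$, and let $X\se S$ be finite and non-empty. If $\chi(x)\leq r$ for all $\chi\in\Omega$ and $x\in X$, then $\omega(X)\leq r$.
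\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:tests}(ii) to the test $\eps^{-1}\sum_{x\in X}(\rho(x-r))^+$. We obtain $\rho\in\ell^1(S)^+$ with $\rho(1)\geq1$ and $\rho x\leq(r+\eps)\rho$ for all $x\in X$. For $s\in X^n$ it follows that $1\leq(\rho s)(s)\leq(r+\eps)^n\rho(s)$. Summing over $s$ gives $|X^n|\leq(r+\eps)^n\|\rho\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
All characters of $G$ equal $1$ on $[G,G]$. Hence (i)$\Rightarrow$(ii) is Lemma~\ref{lem:growth} for $X=A\cup F$.

Assume~(ii). We verify the condition of Proposition~\ref{prop:char} for $\lambda(g)=r^{|g|}$, where $|g|$ is the word length with respect to $A$. Let $B\se G$ be finite, let $F=\{aba^{-1}b^{-1}:a,b\in B\}$ and let $\eta>0$. Denote by $W_{n,m}\se G$ the set of products, in any order, of $n$ factors from $A$ and $m$ factors from $F$. Define
\begin{equation*}
\rho=\sum_{n,m\geq0}(r+\eta)^{-n}(1+\eta)^{-m}\,\mathbf 1_{W_{n,m}} .
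\end{equation*}

We claim that $\rho$ is summable. Fix $r<r'<r+\eta$ and an integer $L\geq1$ so large that
\begin{equation}\label{eq:L}
(r')^{1+1/L}<r+\eta\qquad\text{and}\qquad(r')^{1/L}<1+\eta .
\end{equation}
Put $F_L=[G,G]\cap(A\cup F)^{2L}$. Cut a product representing an element of $W_{n,m}$ into $\lceil(n+m)/L\rceil$ blocks of at most $L$ factors. If $g$ is the product of one block and $h$ is the ordered product of its factors from $A$, then $h^{-1}g\in F_L$. We can therefore replace the block by its factors from $A$, followed by a single element of $F_L$. This shows
\begin{equation*}
W_{n,m}\se(A\cup F_L)^{n+\lceil(n+m)/L\rceil}.
\end{equation*}
Since $\omega(A\cup F_L)\leq r<r'$, there is a constant $c$ with $|W_{n,m}|\leq c\,(r')^{n+(n+m)/L}$ for all $n,m$. The claim now follows from~\eqref{eq:L}.

We have $\rho(1)\geq1$. The inclusions $W_{n,m}A\se W_{n+1,m}$ and $W_{n,m}F\se W_{n,m+1}$ imply
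\begin{equation*}
\rho g\leq(r+\eta)^{|g|}\rho\quad(\forall\,g\in G),\qquad\rho f\leq(1+\eta)\rho\quad(\forall\,f\in F).
\end{equation*}
For $a,b\in B$ we can write $ab=fba$ with $f\in F$, whence
\begin{equation*}
\rho ab-\rho ba\leq\eta\,\rho ba\leq\eta\,(r+\eta)^{|ba|}\rho .
\end{equation*}
The same holds with $a$ and $b$ exchanged. So, given $\eps$, the inequalities~\eqref{eq:weight} hold on $B$ when $\eta$ is small enough.
\end{proof}

For Theorem~\ref{thm:class} we need an obstruction and a counting argument. The obstruction is in the spirit of Plante's action of $\ZZ\wr\ZZ$ on the line~\cite{Plante}: it forces an eigenvalue to vanish.

\begin{lem}\label{lem:index}
Let $G$ be a group, $H<[G,G]$ and $g\in G$. If $gHg^{-1}$ is a subgroup of infinite index in $H$, then $G$ fails the weak eigenfunctional property.
\end{lem}

\begin{proof}
No power $g^k$ with $k>0$ lies in $H$, since otherwise $H=g^kHg^{-k}\se gHg^{-1}$. Let $Y=H\langle g\rangle$, and let $h_1,h_2,\ldots\in H$ represent distinct left cosets of $gHg^{-1}$. Then the sets $h_igY=h_i(gHg^{-1})\langle g\rangle$ are pairwise disjoint subsets of $Y$. Let $G$ act on $\ell^\infty(G)$ by left translations. A $\chi$-eigenfunctional for $\mathbf 1_Y$ would give $1\geq\sum_{i=1}^n\chi(h_ig)=n\chi(g)$ for all $n$. This is impossible because $\chi(g)\chi(g^{-1})=1$.
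\end{proof}

From now on, $G$ is generated by the finite symmetric set $A\ni1$. Suppose that $G$ acts by automorphisms on a group $N$. For a finite set $F\se N$, let $\Pi_n(F)$ be the set of products of at most $n$ elements $g(f)$ with $g\in A^n$ and $f\in F$. We call $N$ \textbf{small} if
\begin{equation*}
\sup_F\ \limsup_{n\to\infty}|\Pi_n(F)|^{1/n}<\infty .
\end{equation*}
Smallness passes to invariant subgroups and to finite direct products.

\begin{lem}\label{lem:small}
\leavevmode
\begin{enumerate}[label=\upshape(\roman*)]
\item If a finite index subgroup $N$ of $[G,G]$ is normal in $G$ and small for the conjugation action, then $\gamma(G,A)<\infty$.
\item A torsion-free nilpotent group of finite Hirsch length is small for any action of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $F\se N$, moving all factors from $A$ to the right gives $(A\cup F)^n\se\Pi_n(F)A^n$. Hence $\omega(A\cup F)$ is bounded independently of $F\se N$. Choose $k$ with $[G,G]\se A^kN$. Any finite $F'\se[G,G]$ lies in $A^kF$ for some finite $F\se N$, and then $\omega(A\cup F')\leq\omega(A\cup F)^{k+1}$.

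(ii) Let $N$ be such a group, of class at most $c\geq1$. Let $\Delta$ be the augmentation ideal of $\QQ[N]$ and put $I=\Delta/\Delta^{c+1}$. This algebra has finite dimension $d$ because $\Delta/\Delta^2\cong\QQ\otimes N/[N,N]$ is finite-dimensional, and $G$ acts on it by automorphisms. By Jennings' theorem~\cite{Jennings}, an element of $N\cap(1+\Delta^{c+1})$ has a positive power in the $(c+1)$th term of the lower central series; here it is therefore trivial. (The general case of that theorem follows from the finitely generated one by passing to a subgroup.) Thus $N$ embeds equivariantly in the group $1+I$.

After rescaling, a basis of $I$ spans a lattice $\Lambda$ closed under multiplication. Fix a submultiplicative norm on $\RR\otimes I$. Choose an integer $q\geq1$ such that every $a\in A$ has operator norm at most $q$ and maps $\Lambda$ into $q^{-1}\Lambda$. Given $F$, choose an integer $m\geq1$ with $f-1\in m^{-1}\Lambda$ and $\|f-1\|\leq m$ for all $f\in F$. For $g\in A^n$, we then have $g(f)=1+x$ with $x\in(mq^n)^{-1}\Lambda$ and $\|x\|\leq mq^n$. We expand a product of at most $n$ such elements, using $I^{c+1}=0$. The result is $1+y$ with
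\begin{equation*}
y\in(mq^n)^{-c}\Lambda\qquad\text{and}\qquad\|y\|\leq c\,(nmq^n)^c .
\end{equation*}
Counting lattice points gives $\limsup_n|\Pi_n(F)|^{1/n}\leq q^{2cd}$, and this bound does not involve $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class} for metabelian groups]
The group $M=[G,G]$ is a finitely generated module over the Noetherian ring $R=\ZZ[G/M]$. Its Krull dimension is the maximum of $\dim R/\fp$ over its associated primes $\fp$. We recall that $\dim R/\fp$ is the transcendence degree of $R/\fp$ over its prime ring in positive characteristic, and exceeds that degree by one in characteristic zero.

Suppose first that $\dim R/\fp\geq2$ for some associated prime. As in~\cite{Jacoboni}, we look for polynomial rings in the submodule $R/\fp$ of $M$. The ring $R/\fp$ is generated by the images of group elements. Hence it contains a polynomial ring $H=\ZZ[x]$ or $H=\FF_p[x,y]$ in which $x$ is the image of some $g\in G$. Then $gHg^{-1}=xH$ has infinite index in $H$, and Lemma~\ref{lem:index} shows that the weak eigenfunctional property fails.

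Suppose now that $M$ has dimension at most one. By Lemma~\ref{lem:small}(i) and Theorem~\ref{thm:growth}, it remains only to show that $M$ is small. By primary decomposition, $M$ embeds in a finite product of finitely generated modules $M'$, each having a single associated prime $\fp$, with $\dim R/\fp\leq1$. Thus $\fp^kM'=0$ for some $k$, and elements outside $\fp$ act injectively on $M'$. We show that each $M'$ is small.

If $\fp\cap\ZZ=0$, then $M'$ is torsion-free and $\QQ\otimes R/\fp$ is a number field. Filtering by the submodules $\fp^jM'$, we see that $\QQ\otimes M'$ is finite-dimensional. So Lemma~\ref{lem:small}(ii) applies.

Otherwise $\fp$ contains a prime number $p$. By Noether normalization, there is $\xi\in R$ such that $R/\fp$ is a finitely generated module over $\ZZ[X]$, with $X$ acting as $\xi$. The same filtration shows that $M'$ is generated over $(\ZZ/p^k)[X]$ by finitely many elements $m_1,\ldots,m_d$. Choose $e$ such that all $am_j$ with $a\in A$ are combinations of these generators with coefficients of degree at most $e$. The action of $G$ commutes with $X$. Therefore every element of $\Pi_n(F)$ is such a combination with coefficients of degree at most $en+e_F$, where $e_F$ depends only on $F$. It follows that $\limsup_n|\Pi_n(F)|^{1/n}\leq p^{kde}$.
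\end{proof}

We note for the next proof that $\QQ\otimes M$ was seen to be finite-dimensional when $M$ has dimension at most one. We shall also use standard facts on linear groups, for which we refer to~\cite{Wehrfritz}. In particular, if a linear group is virtually nilpotent or virtually solvable, then the identity component of its Zariski closure is nilpotent or solvable, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:class} for linear groups]
Write $N=[G,G]$, and suppose that $N$ is virtually nilpotent of finite Hirsch length. By Selberg's lemma, $G$ has a torsion-free normal subgroup of finite index. Intersect it with $N$ and with the identity component of the Zariski closure of $N$. The result is torsion-free nilpotent, normal in $G$ and of finite index in $N$. Lemma~\ref{lem:small} gives $\gamma(G,A)<\infty$, which implies the weak eigenfunctional property by Theorem~\ref{thm:growth}.

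Conversely, assume that property. By Lemma~\ref{lem:growth} with $r=1$, all finitely generated subgroups of $N$ have subexponential growth. Hence $G$ contains no non-abelian free group, and it is virtually solvable by the Tits alternative~\cite{Tits}. By the Lie--Kolchin theorem, $G$ has a triangularizable normal subgroup $G_0$ of finite index. The group $U=[G_0,G_0]$ is unipotent, hence nilpotent. It is normal in $G$ and contained in $N$.

The commutator subgroup of the finitely generated metabelian group $G_0/[U,U]$ is $M=U/[U,U]$. If $M$ had dimension at least two, the previous proof would give a subgroup of $M$ that some element of $G_0$ conjugates into itself with infinite index. Its preimage in $U$ would contradict Lemma~\ref{lem:index} for $G$. So $\QQ\otimes M$ is finite-dimensional. The lower central factors of $U$ are quotients of tensor powers of $M$, and thus $U$ has finite Hirsch length. Moreover $G/U$ is finitely generated and virtually abelian, and hence so is $N/U$. In particular, $N$ has finite Hirsch length.

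Zariski closed unipotent groups over $\CC$ are connected. Consequently, a finitely generated subgroup of $U$ whose closure has maximal dimension is Zariski dense in $U$. Adjoining lifts of finitely many generators of $N/U$, we obtain a finitely generated subgroup $L<N$ that is Zariski dense in $N$. It is virtually solvable of subexponential growth, hence virtually nilpotent by the Milnor--Wolf theorem~\cite{Milnor,Wolf}. Its Zariski closure is then virtually nilpotent, and so is $N$.
\end{proof}

\begin{rem}
Two questions about the weak property are not settled here. We do not know whether it implies $\gamma(G,A)<\infty$ for every finitely generated group, since a priori the eigenvalues need not be bounded uniformly over all actions. Nor do we know whether it passes to a product when both factors are uncountable and neither satisfies $\EE(\Omega)$ for a Lindel\"of set $\Omega$. Neither issue arises for the eigenfunctional property itself.
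\end{rem}

\end{document}
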